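\documentclass[12pt,reqno]{amsart}

\usepackage{amsfonts,amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{\bf{Remark}}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\UC}{{\rm UC}}
\newcommand{\BUC}{{\rm BUC}}
\newcommand{\al}{\alpha}
\newcommand{\gam}{\gamma}
\newcommand{\del}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\kap}{\kappa}
\newcommand{\lam}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Lam}{\Lambda}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\newcommand{\pl}{\partial}
\newcommand{\dist}{{\rm dist}\,}
\newcommand{\Div}{{\rm div}\,}
\newcommand{\tr}{{\rm tr}\,}

\begin{document}
\title[Asymptotic speed in planar stationary ergodic media]
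{Existence of asymptotic speed for the curvature G-equation and the birth and spread equation in planar stationary ergodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the curvature G-equation in a stationary ergodic planar flow with bounded stream function has a deterministic asymptotic speed in every direction, and that it homogenizes almost surely. The flow may be arbitrarily strong, and no mixing is assumed. The proof combines an abstract existence theorem for planar growth models with a bound on the width of fronts. We then apply the result to the birth and spread equation with a random source.
\end{abstract}

\maketitle

\section{Introduction}
Giga, Mitake, Ohtsuka and Tran \cite{GMOT} showed that a crystal surface growing by birth and spread from a compactly supported source has an asymptotic speed. Here we take up this question when the inhomogeneity is random and fills the whole plane. We consider the degenerate parabolic equations
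\begin{align*}
{\rm(C)}\qquad& u_t-\Big(\Div\Big(\frac{Du}{|Du|}\Big)+1\Big)|Du|=f,\\
{\rm(G)}\qquad& u_t+b\cdot Du-\sig\Big(a+d\,\Div\Big(\frac{Du}{|Du|}\Big)\Big)|Du|=0
\end{align*}
in $\R^2\times(0,\infty)$, with $u(\cdot,0)=u_0$ in $\UC(\R^2)$, the space of uniformly continuous functions. Equation (C) is the birth and spread equation of \cite{GMT,GMOT}. Equation (G) moves the superlevel sets of $u$ with normal velocity $V=\sig(a+d\kap)+b\cdot n$, where $n$ is the outer normal and $\kap$ is the curvature, negative for a disc. Written for $-u$, it is the \textit{curvature G-equation} of turbulent combustion \cite{XYR}, with laminar speed $a$, Markstein length $d$ and fluid velocity $b$.

The source $f=f(x,\om)$ and the coefficients $(a,d,b)=(a,d,b)(x,t,\om)$ are random fields on a probability space $(\Omega,\mathcal F,\bP)$, which carries a measurable, measure preserving and ergodic action $(\theta_y)_{y\in\R^2}$. They are \textit{stationary}: replacing $\om$ by $\theta_y\om$ amounts to replacing $x$ by $x+y$. For (G) we assume that, for some constant $K\ge1$,
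\begin{equation}\label{H1}
\begin{cases}
a,d,b \text{ are $K$-Lipschitz in $(x,t)$ and $1$-periodic in $t$},\\
K^{-1}\le a,d\le K,\quad |b|\le K,\quad b=(-\psi_{x_2},\psi_{x_1})\text{ with }|\psi|\le K,
\end{cases}
\end{equation}
and that
\begin{equation}\label{H2}
\text{either $\sig(s)=\max\{s,0\}$, or $\sig(s)=s$ and $d$ is constant.}
\end{equation}
Steady flows are included, and $|b|$ may be much larger than $a$. For planar data $u_0(x)=p\cdot x$, we ask whether the \textit{asymptotic speed}
\begin{equation}\label{goal}
\lim_{t\to\infty}\frac{u(x,t)}{t}
\end{equation}
exists. For (G), this is the effective burning velocity.

The known approaches to \eqref{goal} rely on compactness, convexity or independence. If the medium is periodic or the source is compactly supported, one needs a bound on the oscillation of $u$ which is uniform in time. It comes from gradient estimates in \cite{LS,GMOT}, and from planar geometry in the work of Caffarelli and Monneau \cite{CM} on the case $b=0$. Gao, Long, Xin and Yu \cite{GLXY} obtained it for (G) in cellular flows by analyzing a game. If $d=0$, then (G) has a control formula, and the subadditive ergodic theorem applies to steady random flows \cite{NN,CS}; see \cite{BIN} for time-dependent ones. With curvature, the results in random media use concentration inequalities. Armstrong and Cardaliaguet \cite{AC} treated coercive equations with a finite range of dependence, and Feldman \cite{F} treated positive forcing in the plane under the same independence assumption, with $b=0$. Random obstacles are studied by Fischer and Ingmanns \cite{FI}. We know of no result for (G) in a strong random flow, even with a finite range of dependence.

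There are also two negative results to keep in mind. In three dimensions the asymptotic speed can fail to exist already in periodic media \cite{CM,MMTXY}. In the plane, coercive nonconvex Hamilton-Jacobi equations can fail to homogenize in stationary ergodic media \cite{Z,FS}. Equation (G) is neither coercive nor convex.

We prove that \eqref{H1}, \eqref{H2} and ergodicity are nevertheless enough. For (G), the limit \eqref{goal} exists almost surely for every $p$, it is deterministic, and the equation homogenizes for all $u_0\in\UC(\R^2)$ (Theorem \ref{thm:G}). For (C) with a bounded Lipschitz source $f\ge0$, the limit exists whenever $|p|>\sup f$. It exists for every $p$, and (C) homogenizes, if $f$ is nearly maximal on a unit disc with positive probability (Theorem \ref{thm:C}).

Section \ref{sec:flow} contains basic facts on level set flows and a Trotter-Kato approximation. In Section \ref{sec:existence}, we prove the existence of asymptotic speed for abstract arrival times satisfying four assumptions (A1)--(A4). The directions in which the speed exists form a closed set, and we exclude a gap in this set by following the two corners formed by the fronts at its ends. In Section \ref{sec:application}, we verify (A1)--(A4) for (G) and deduce the two theorems. The main estimate there says that fronts have bounded width. It comes from the Gauss-Bonnet formula, and it takes the place of the gradient bound in \cite{GMOT}.

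\section{Level set flows and a Trotter-Kato approximation}\label{sec:flow}
In this section $\om$ is fixed. We write $B_r=B(0,r)$ for open discs, and set
\[
L(p,X):=\tr\Big(\Big(I-\frac{p\otimes p}{|p|^2}\Big)X\Big),\qquad
F(x,t,p,X):=\sig\big(a|p|+dL(p,X)\big)-b\cdot p,
\]
so that (G) reads $u_t=F(x,t,Du,D^2u)$. Solutions are understood in the viscosity sense, with the semicontinuous envelopes $F^\ast,F_\ast$ at $p=0$.

We use the following standard facts \cite{CIL,GGIS,G-book,CM}. A subsolution and a supersolution of at most linear growth, which are initially separated by a uniformly continuous function, remain ordered. (In the usual proof with the penalty $N|x-y|^4$, the $x$-dependence costs $CN|x-y|^4$, because $a,b,\sqrt d$ are Lipschitz and $\sig$ is nondecreasing and Lipschitz.) For $u_0\in\UC(\R^2)$ there is a unique solution, and it is uniformly continuous for bounded times. Solutions converge locally uniformly when the coefficients and the initial data do so with uniform bounds and moduli. For (G), a nondecreasing continuous function of a subsolution or supersolution is again one. Moreover, if $u$ solves (G), then $\mathbf 1_{\{u\ge\lam\}}$ is a subsolution and $\mathbf 1_{\{u>\lam\}}$ is a supersolution.

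For an open set $U$, let $\Phi_t(U):=\{u(\cdot,t)>0\}$, where $u$ solves (G) and $\{u_0>0\}=U$. This set does not depend on the choice of $u_0$, so we may take $0\le u\le1$. The map $\Phi_t$ preserves inclusions, and $\Phi_{k+t}=\Phi_t\circ\Phi_k$ for $k\in\N$. The function
\[
\zeta(x,t):=\sqrt{1+|x|^2}-1+4Kt
\]
and its translates are strict supersolutions, and their negatives are subsolutions. Comparison with $(\zeta(x-x_0,t-s)-4K)_+$ shows that, for $R_1:=4K+2$,
\begin{equation}\label{finite}
\Phi_t(U)\subset\Phi_s(U)+B_{R_1}\qquad\text{if } 0\le s\le t\le s+1.
\end{equation}
The next lemma is a weak substitute for a finite domain of dependence.

\begin{lem}\label{lem:local}
For each $k\in\N$ there is $\ell_k$, depending only on $k$ and $K$, such that $x\in\Phi_k(U)$ implies $x\in\Phi_k\big((U\cap B(x,\ell_k))+B_1\big)$.
\end{lem}

\begin{proof}
Otherwise there are coefficients $(a_j,d_j,b_j)$ and open sets $U_j$ for which the claim fails with $x=0$ and radius $j$. Let $u_j,v_j$ be the solutions with initial data $(1-\dist(\cdot,U_j))_+$ and $(1-\dist(\cdot,U_j\cap B_j))_+$. Then $u_j(0,k)=1$ and $v_j(0,k)=0$. Along a subsequence, the coefficients converge locally uniformly, and the two initial data converge to the same Lipschitz function. Hence $u_j$ and $v_j$ have the same limit, which is impossible.
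\end{proof}

We next bound $F$ from below by a simpler operator. Set $d_0:=\inf d$ and $a_0:=K^{-3}/3$. By \eqref{H2} we have $\sig(s)\ge(d_0/d)s$, and so $F\ge3a_0|p|+d_0L-b\cdot p$. Mollifying $\psi$ in $x$, we obtain a stream function $\psi_0$ whose velocity field $b_0$ is smooth in $x$ and satisfies $|b-b_0|\le a_0$ and $|\psi_0|,|b_0|,|Db_0|\le K$. Thus
\begin{equation}\label{lower}
F\ge F_1+F_2+F_3+a_0|p|,\qquad F_1:=a_0|p|,\quad F_2:=d_0L,\quad F_3:=-b_0\cdot p.
\end{equation}
Fix $s\ge0$, $h>0$ and a bounded Lipschitz function $w_0$. Let $w^h$ be the continuous function with $w^h(\cdot,s)=w_0$ which solves $w_t=3F_i$ on the $i$-th third of each interval $[s+jh,s+(j+1)h]$. The following is an instance of the method of \cite{BS}.

\begin{lem}\label{lem:TK}
As $h\to0$, $w^h$ converges locally uniformly to the solution $w$ of $w_t=F_1+F_2+F_3$ with $w(\cdot,s)=w_0$.
\end{lem}

\begin{proof}
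Barriers built from $\zeta$ show that both half-relaxed limits equal $w_0$ at time $s$. Let a smooth $\varphi$ touch the upper limit strictly from above at $(x_0,t_0)$, and let $\al_i$ be the value of $F_i^\ast$ on $\varphi$ there. Let $\chi^h(t)$ be continuous, with $\chi^h(s)=0$ and slope $3\al_i-\sum_j\al_j$ on the $i$-th thirds. It is $h$-periodic, so $\chi^h\to0$. Along a subsequence, $w^h-\varphi-\chi^h$ has local maxima at points tending to $(x_0,t_0)$, whose times lie in left-open, right-closed thirds of the same type $i$. At these points
\[
\varphi_t+3\al_i-\textstyle\sum_j\al_j\le3\al_i+o(1).
\]
Hence the upper limit is a subsolution. In the same way the lower limit is a supersolution, and the comparison principle applies.
\end{proof}

\section{Existence of asymptotic speed}\label{sec:existence}
No equation appears in this section. For every nonempty $A\subset\R^2$ and $x\in\R^2$, we are given a random variable $\tau(A,x)=\tau(A,x,\om)\in[0,\infty)$, thought of as the time needed by the growth from $A$ to reach $x$. We make the following assumptions, with deterministic constants $C_0\ge1$ and $\ell_k$.
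\begin{itemize}
\item[(A1)] $\tau(A,x,\theta_y\om)=\tau(A+y,x+y,\om)$, and $\tau(E,\cdot)\le\tau(A,\cdot)$ if $A\subset E$.
\item[(A2)] $\tau(A,\cdot)=0$ on $A$, $\dist(x,A)\le C_0(1+\tau(A,x))$, and
\[
|\tau(A,x)-\tau(A,y)|\le C_0(1+|x-y|).
\]
\item[(A3)] $\tau(A,x)\le\sup_{y\in E}\tau(A,y)+\tau(E,x)+C_0$ for every nonempty $E$.
\item[(A4)] If $k\in\N$ and $\tau(A,x)\ge k$, then there is a nonempty set $A'\subset B(x,\ell_k)$ such that $\tau(A',x)\le k$ and $\tau(A,\cdot)\le\tau(A,x)-k$ on $A'$.
\end{itemize}
Nothing is required of the growth of $\ell_k$. We also do not assume that $\tau(A,x)$ is close to $\inf_{y\in A}\tau(\{y\},x)$, as it would be for a control problem. By (A2) and (A3),
\begin{equation}\label{shift}
|\tau(A+y,x)-\tau(A,x)|\le C_0(2+|y|).
\end{equation}

\begin{lem}\label{lem:back}
For each $\eta>0$ there is a deterministic $\Lam=\Lam(\eta)$ with the following property. For every pair $(A,E)$ of nonempty sets, $x\in\R^2$ and $0\le t\le\tau(A,x)$, there is $y$ with $|y-x|\le\Lam t$ and
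\[
\tau(A,y)\le\tau(A,x)-t+\Lam,\qquad \tau(E,y)\ge\tau(E,x)-(1+\eta)t.
\]
\end{lem}

\begin{proof}
Fix an integer $k\ge2C_0/\eta$. If $\tau(A,x)\ge k$, take $A'$ from (A4). By (A3), $\tau(E,x)\le\sup_{A'}\tau(E,\cdot)+k+C_0$. So some $x'\in B(x,\ell_k)$ satisfies
\[
\tau(A,x')\le\tau(A,x)-k,\qquad\tau(E,x')\ge\tau(E,x)-(1+\eta)k.
\]
Perform this step $\lfloor t/k\rfloor$ times, stopping earlier if $\tau(A,\cdot)$ falls below $k$. The last point has the required properties with $\Lam=k+\ell_k$.
\end{proof}

Set $\tau^\ep(A,x):=\ep\tau(A/\ep,x/\ep)$. For fixed $\om$, a \textit{scaling limit} is a cluster point $m$ of $\tau^\ep$ as $\ep\to0$, for pointwise convergence in $(A,x)$. By (A2) and Tychonoff's theorem, every sequence $\ep_j\to0$ produces one. For each $A$ the convergence is locally uniform in $x$, the function $m(A,\cdot)$ is $C_0$-Lipschitz, and
\begin{equation}\label{m-bounds}
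C_0^{-1}\dist(x,A)\le m(A,x)\le C_0\dist(x,A).
\end{equation}

\begin{lem}\label{lem:limit}
Let $m$ be a scaling limit, $\eta>0$ and $\Lam=\Lam(\eta)$.
\begin{itemize}
\item[(i)] For every pair $(A,E)$ and $0\le t\le m(A,x)$, there is $y\in\ol B(x,\Lam t)$ with $m(A,y)\le m(A,x)-t$ and $m(E,y)\ge m(E,x)-(1+\eta)t$.
\item[(ii)] If $A$ is closed, $m(A,x)\le t$ and $A\cap\ol B(x,\Lam t)\subset E$, then $m(E,x)\le(1+\eta)t$.
\item[(iii)] Let $p\ne0$. Suppose that $m(A_j,0)\to\infty$ and $m(A_j,y)-m(A_j,0)\to p\cdot y$ locally uniformly for some sets $A_j$. Then
\begin{equation}\label{plane}
m(\{y:p\cdot y\le s\},x)=(p\cdot x-s)_+\qquad\text{for all } s\in\R,\ x\in\R^2.
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
Part (i) is the limit of Lemma \ref{lem:back}. For (ii), use (i) with $m(A,x)$ in place of $t$. The point $y$ then lies in $A\cap\ol B(x,\Lam t)$, so $m(E,y)=0$.

For (iii), let $H=\{p\cdot y\le s\}$ and $t_0=p\cdot x-s>0$. Applying (i) to $(H,A_j)$ with $t=m(H,x)$, we get a bounded sequence $y_j\in H$ with $m(A_j,x)-m(A_j,y_j)\le(1+\eta)t$. Hence $t_0\le(1+\eta)m(H,x)$. Applying (i) to $(A_j,H)$ with $t=t_0+\eta$, we get points which lie in $H$ for large $j$. Hence $m(H,x)\le(1+\eta)(t_0+\eta)$. Let $\eta\to0$.
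\end{proof}

We define the deterministic set
\[
\Sigma:=\Big\{p\ne0\,:\,\lim_{r\to\infty}r^{-1}\tau(\{y:p\cdot y\le-r\},0)=1\ \text{almost surely}\Big\}.
\]
It lies in $\{C_0^{-1}\le|p|\le C_0\}$ and meets each ray from the origin at most once. Our aim is to show that it meets every ray.

By the ergodic theorem \cite[Chapter 7]{JKO}, for any event $G$, almost surely $\mathbf 1_G(\theta_{x/\ep}\om)\to\bP(G)$ weakly in $L^2_{\rm loc}(\R^2)$. Hence, if $\bP(G)>0$, then almost surely
\begin{equation}\label{dense}
\text{for every $x\in\R^2$ there are $y_\ep$ with $\theta_{y_\ep}\om\in G$ and $\ep y_\ep\to x$.}
\end{equation}

\begin{lem}\label{lem:cone}
Let $S$ be a closed cone and $Q$ an open cone disjoint from $S$. Suppose that
\[
g(\xi):=\lim_{r\to\infty}r^{-1}\tau(S-r\xi,0)
\]
exists almost surely for each $\xi\in Q$. Then $g$ is deterministic, positive, Lipschitz and positively $1$-homogeneous. Almost surely, every scaling limit satisfies
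\begin{equation}\label{cone}
m(S+x-\xi,x)=g(\xi)\qquad\text{for all } x\in\R^2,\ \xi\in Q.
\end{equation}
Moreover, $Dg(\xi)\in\Sigma$ at every point of differentiability.
\end{lem}

\begin{proof}
By (A1), (A2) and \eqref{shift}, $g(\xi)$ is invariant under all $\theta_y$, hence deterministic, and $g$ has the other listed properties. Fix $\xi$. By Egorov's theorem and \eqref{shift}, the convergence is uniform on an event $G$ of positive probability. With $y_\ep$ from \eqref{dense}, we get $\tau^\ep(S+\ep y_\ep-\xi,\ep y_\ep)\to g(\xi)$. By (A2) and \eqref{shift}, we may replace $\ep y_\ep$ by $x$. This gives \eqref{cone} for a countable dense set of $\xi$, and then for all $\xi$ by continuity.

If $g$ is differentiable at $\xi$, then $Dg(\xi)\cdot\xi=g(\xi)>0$ and
\[
m(S-j\xi,y)-m(S-j\xi,0)=g(j\xi+y)-g(j\xi)\to Dg(\xi)\cdot y
\]
locally uniformly. By Lemma \ref{lem:limit}(iii), $Dg(\xi)\in\Sigma$.
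\end{proof}

Taking a half-plane for $S$, we see that for each $p\in\Sigma$, almost surely all scaling limits satisfy \eqref{plane}. Lemma \ref{lem:limit}(iii), applied to $A_j=\{p_j\cdot y\le-j\}$, then shows that $\Sigma$ is closed. The central step is the following.

\begin{prop}\label{prop:wedge}
Let $p_1,p_2\in\Sigma$ be linearly independent, and set
\[
H_i:=\{p_i\cdot y\le0\},\qquad W:=H_1\cap H_2,\qquad W':=H_1\cup H_2,\qquad Q:=\R^2\setminus W'.
\]
For every $\xi\in Q$, the limits
\[
\al(\xi):=\lim_{r\to\infty}r^{-1}\tau(W-r\xi,0),\qquad\beta(\xi):=\lim_{r\to\infty}r^{-1}\tau(W'-r\xi,0)
\]
exist almost surely. Moreover, $\al(\xi+z)\ge\al(\xi)$ and $\beta(\xi+z)\ge\beta(\xi)$ for all $z\in\ol Q$.
\end{prop}

\begin{proof}
Fix $\xi\in Q$ and put $\xi_i=p_i\cdot\xi>0$. For now, define $\al$ as the lower limit of the first ratio and $\beta$ as the upper limit of the second. They are invariant under all $\theta_y$, hence deterministic. Since $W\subset H_i\subset W'$,
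\[
0<\beta\le\xi_i\le\al\qquad(i=1,2).
\]
Fix $0<\del<\min\{1,\beta\}$. Below, $C$ depends only on $C_0$ and $\xi$. The constant $C_\del$ may also depend on $\del$, but not on the parameters $\rho,r_1,N,n$ introduced later.

\smallskip
\textit{Step 1. Points far from the corner.}
We claim that for every sufficiently small $\rho\in(0,1)$, almost surely, for all $z$ with $|z|$ large and $r=\lfloor\rho|z|\rfloor$,
\begin{equation}\label{good}
\begin{cases}
\tau(W-r\xi,z)\le(\al+\del)r&\text{if } z\in W,\\
\tau(W'-r\xi,z)\ge(\beta-\del)r&\text{if } z\in\ol Q.
\end{cases}
\end{equation}
After rescaling with $\ep=1/r$, it suffices to prove for every scaling limit $m$ and $|z|=1/\rho$ that $m(W-\xi,z)<\al+\del$ if $z\in W$, and $m(W'-\xi,z)>\beta-\del$ if $z\in\ol Q$. Choose $\eta<\del/\al$ and $\Lam=\Lam(\eta)$. By symmetry, assume that $|p_2\cdot z|\ge|p_1\cdot z|$. If $\rho$ is small, then $\ol B(z,\Lam\al)$ does not meet the line $\pl H_2-\xi$.

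If $z\in W$, then $W-\xi$ and $H_1-\xi$ agree in this disc. As $m(H_1-\xi,z)\le\xi_1$ by \eqref{plane}, Lemma \ref{lem:limit}(ii) gives $m(W-\xi,z)\le(1+\eta)\xi_1<\al+\del$. If $z\in\ol Q$, then $W'-\xi$ and $H_1-\xi$ agree in the disc. So $t=m(W'-\xi,z)$ either exceeds $\al$ or satisfies $\xi_1\le m(H_1-\xi,z)\le(1+\eta)t$. In both cases $t>\beta-\del$.

\smallskip
\textit{Step 2. Good positions of the corner.}
Fix such a $\rho$, and an integer $r_1$ which is large in terms of $\del$. Let $G_N$ be the event that, for every $z\in\Q^2$, each line of \eqref{good} holds for some integer $r$ with $r_1\le r\le N+\rho|z|$. The integer may depend on $z$ and on the line. Step 1 provides such integers for large $|z|$. For $z$ in a bounded set, they are provided by (A2) and the definitions of $\al$ and $\beta$. Hence the events $G_N$ increase to an event of full probability. Let
\[
b_N(n):=\#\{0\le k<n\,:\,\theta_{-k\xi}\om\notin G_N\}.
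\]
By Birkhoff's theorem, $b_N(n)/n$ converges to the conditional probability of $\Omega\setminus G_N$ given the $\theta_{-\xi}$-invariant events. Therefore
\begin{equation}\label{bad}
\lim_{N\to\infty}\lim_{n\to\infty}b_N(n)/n=0\qquad\text{almost surely.}
\end{equation}
By (A2), on $G_N$ the inequalities \eqref{good} are available for all real $z$, with an additive error $2C_0$ and $r_1\le r\le N+1+\rho|z|$.

\smallskip
\textit{Step 3. The convex corner.}
Let $n\in\N$, $z\in W$ and $A=W-n\xi$. Starting from $k_0=0$ and $z_0=nz$, we construct integers $k_j\le n$ and points $z_j\in W-k_j\xi$. We stop if $k_j=n$.

If $\theta_{-k_j\xi}\om\notin G_N$, set $k_{j+1}=k_j+1$ and $z_{j+1}=z_j-\xi$. Then $\tau(A,z_j)\le\tau(A,z_{j+1})+C$.

Otherwise, let $r$ be the integer associated with the point $z_j+k_j\xi\in W$ in the environment $\theta_{-k_j\xi}\om$. If $k_j+r>n$, we stop. If not, set $k_{j+1}=k_j+r$ and $E=W-k_{j+1}\xi$, so that $t:=\tau(E,z_j)\le(\al+\del)r+2C_0$. Lemma \ref{lem:back} for the pair $(E,A)$, with $\eta=\del$, gives a point $y$ with $\tau(E,y)\le\Lam(\del)$. By (A2), there is $z_{j+1}\in E$ within distance $C_\del$ of $y$. Then $|z_{j+1}-z_j|\le C_\del r$ and
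\[
\tau(A,z_j)-\tau(A,z_{j+1})\le(1+\del)t+C_\del\le(\al+C\del)r,
\]
where we used $r\ge r_1$.

Let $J$ be the last index. We have $|z_J+k_J\xi|\le(|z|+C_\del)n$, and so the stopping rule gives
\begin{equation}\label{rest}
n-k_J\le N+1+\rho(|z|+C_\del)n.
\end{equation}
Since $z_J-(n-k_J)\xi\in A$, summing over the steps yields
\[
\tau(A,nz)\le(\al+C\del)n+Cb_N(n)+C(1+n-k_J).
\]
Divide by $n$, and let $n\to\infty$, $N\to\infty$, $\rho\to0$ and $\del\to0$, in this order and along sequences. By \eqref{bad} and \eqref{rest}, almost surely
\begin{equation}\label{upper-W}
\limsup_{n\to\infty}n^{-1}\tau(W-n\xi,nz)\le\al\qquad\text{for all } z\in W.
\end{equation}

\smallskip
\textit{Step 4. The concave corner.}
Now let $z\in\ol Q$ and $A=W'-n\xi$. We construct $z_j\in\ol Q-k_j\xi$ with the same initial values and stopping rule. If $\theta_{-k_j\xi}\om\notin G_N$, set $k_{j+1}=k_j+1$ and $z_{j+1}=z_j$. Otherwise take $r$ from the second line of \eqref{good} and, unless we stop, set $k_{j+1}=k_j+r$ and $E=W'-k_{j+1}\xi$. Since $A\subset E$,
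\[
\tau(A,z_j)\ge\tau(E,z_j)\ge(\beta-\del)r-2C_0=:(1+2\del)t>0.
\]
Let $z_{j+1}$ be the point given by Lemma \ref{lem:back} for $(A,E)$, this $t$ and $\eta=\del$. Then $\tau(E,z_{j+1})>0$, so $z_{j+1}\in Q-k_{j+1}\xi$. Also $|z_{j+1}-z_j|\le C_\del r$ and
\[
\tau(A,z_j)-\tau(A,z_{j+1})\ge t-\Lam(\del)\ge(\beta-C\del)r.
\]
Thus \eqref{rest} holds again, and $\tau(A,nz)\ge(\beta-C\del)(k_J-b_N(n))$. Passing to the limit as before, almost surely
\begin{equation}\label{lower-W}
\liminf_{n\to\infty}n^{-1}\tau(W'-n\xi,nz)\ge\beta\qquad\text{for all } z\in\ol Q.
\end{equation}

Taking $z=0$ in \eqref{upper-W} and \eqref{lower-W}, and using \eqref{shift}, we see that both limits exist. By \eqref{cone}, the two inequalities now say that $\al(\xi+z)\le\al(\xi)$ if $z\in W$ and $\xi+z\in Q$, and that $\beta(\xi+z)\ge\beta(\xi)$ if $z\in\ol Q$. Since $W=-\ol Q$, the proof is finished.
\end{proof}

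\begin{thm}\label{thm:main}
Assume {\rm(A1)--(A4)}. There is a deterministic, positive and continuous function $c$ on the unit circle such that, almost surely,
\[
\lim_{\ep\to0}\tau^\ep(\{y:e\cdot y\le s\},x)=\frac{(e\cdot x-s)_+}{c(e)}\qquad\text{for all } |e|=1,\ s\in\R,\ x\in\R^2.
\]
\end{thm}

\begin{proof}
For $\xi\ne0$, the process $\tau(\{-l\xi\},-k\xi)+C_0$, $0\le k<l$, is stationary, subadditive by (A3), and bounded by $C(l-k)$. By Kingman's theorem \cite{St}, Lemma \ref{lem:cone} applies with $S=\{0\}$. Since $Dg(\xi)\cdot\xi=g(\xi)\ge|\xi|/C_0$ for almost every $\xi$ and $\Sigma$ is bounded, $\Sigma$ meets every open half-plane $\{p:p\cdot\xi>0\}$.

Suppose that $\Sigma$ misses a ray. As $\Sigma$ is compact, this ray lies in a maximal open sector free of points of $\Sigma$. The sector has opening less than $\pi$, and it is spanned by some $p_1,p_2\in\Sigma$. Let $\al,\beta$ be given by Proposition \ref{prop:wedge}. By their monotonicity, their gradients lie in the closed sector. By Lemma \ref{lem:cone}, they also lie in $\Sigma$. Hence
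\[
D\al,\,D\beta\in\{p_1,p_2\}\qquad\text{almost everywhere in } Q.
\]
Define $\xi_\ast\in Q$ by $p_1\cdot\xi_\ast=p_2\cdot\xi_\ast=1$. The Lipschitz functions $\al,\beta$ have derivative $1$ in the direction $\xi_\ast$ almost everywhere. Thus $\al(\xi_\ast)=\al(2\xi_\ast)-\al(\xi_\ast)=1$, and likewise $\beta(\xi_\ast)=1$. For $p=(p_1+p_2)/2$ we have
\[
W-r\xi_\ast\subset\{y:p\cdot y\le-r\}\subset W'-r\xi_\ast.
\]
By (A1), $p\in\Sigma$, which contradicts the choice of the sector.

Therefore $\Sigma=\{e/c(e):|e|=1\}$, and $c$ is continuous because $\Sigma$ is compact. Almost surely, all scaling limits satisfy \eqref{plane} for $p$ in a countable dense subset of $\Sigma$. Lemma \ref{lem:limit}(iii) extends this to all $p\in\Sigma$.
\end{proof}

\begin{rem}
The covering of a line by good and bad steps is modeled on Steele's proof of Kingman's theorem \cite{St}. The passage from a limit shape to planar speeds at its smooth points is familiar; see \cite{LZ}. Working with a closed set of slopes, and with Riemann problems between them, recalls the treatment of one-dimensional particle systems in \cite{BGRS}. The dimension enters in Step 1: away from a single point, a planar wedge looks like a half-plane whose speed is already known.
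\end{rem}

\section{Applications}\label{sec:application}
\subsection{Bounded width of fronts}\label{subsec:width}
We return to (G), with $\om$ fixed and the notation of Section \ref{sec:flow}. Set $\gam:=a_0/(600K)$ and $R_0:=1/\gam$.

\begin{prop}\label{prop:width}
Assume \eqref{H1} and \eqref{H2}. There is $T\in\N$, depending only on $K$, such that for every nonempty $A\subset\R^2$ the sets $U_t=\Phi_t(A+B_{R_0})$ satisfy
\[
U_s+B_{R_0}\subset U_t\qquad\text{whenever } s\ge0,\ t\ge s+T.
\]
\end{prop}

Estimates of this kind for $b=0$ are in \cite{CM,F}. For $d=0$, waiting times are controlled by volume growth and the isoperimetric inequality \cite{CNS,BIN}. We follow the second idea, using the weighted area and perimeter
\[
\mu(E):=\int_E\phi\,dx,\qquad P(E):=\int_{\pl E}\phi\,d\mathcal H^1,\qquad\phi(x):=e^{-\gam\sqrt{1+|x|^2}}.
\]
Note that $|D\phi|\le\gam\phi$. We call an open or compact set \textit{large} if each of its components has area greater than $\gam^{-2}$. Every compact subset of a large open set $U$ lies in a large compact subset of $U$. A \textit{smooth set} is a compact two-dimensional submanifold with smooth boundary.

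\begin{lem}\label{lem:GB}
If $E$ is a large smooth set, then $-\int_{\pl E}\phi\kap\,d\mathcal H^1\le2\pi\gam P(E)$.
\end{lem}

\begin{proof}
We may assume that $E$ is connected. For almost every $r$, the circle $\pl B_r$ meets $\pl E$ transversally, in $N(r)$ points. The corners of $E\cap\ol B_r$ are convex, so the Gauss-Bonnet formula gives
\[
-\int_{\pl E\cap B_r}\kap+\frac{\mathcal H^1(E\cap\pl B_r)}{r}\le2\pi\,\#\{\text{components of }E\cap\ol B_r\}.
\]
The first term is therefore at most $2\pi$ if $E\subset B_r$, and at most $0$ if $\pl B_r\subset E$. In the remaining case, each component contains an arc of $\pl B_r$ with two endpoints on $\pl E$, and the first term is at most $\pi N(r)$. Regard $\phi$ as a function of $r$, multiply by $-\phi'(r)\ge0$ and integrate. By the coarea formula,
\[
-\int_{\pl E}\phi\kap\le\pi\gam P(E)+2\pi\min_E\phi\le\pi\gam P(E)+\frac{2\pi P(E)}{\mathcal H^1(\pl E)}.
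\]
Finally, $\mathcal H^1(\pl E)\ge2/\gam$ by the isoperimetric inequality.
\end{proof}

The next lemma is a weighted form of Kneser's estimate for parallel sets \cite{Kn}.

\begin{lem}\label{lem:dilate}
Let $E$ be a nonempty compact set and $0<\rho\le1$. There is a smooth set $E'$, all of whose components meet $E$, such that
\[
E+\ol B_{\rho/2}\subset E'\subset E+B_\rho\qquad\text{and}\qquad\rho P(E')\le20\,\mu(E'\setminus E).
\]
\end{lem}

\begin{proof}
Let $g=\dist(\cdot,E)$ and $I(r)=\mu(\{0<g<r\})$. Let $\Pi(x)\in E$ be a Borel choice of a nearest point to $x$. Since $(x-x')\cdot(\Pi(x)-\Pi(x'))\ge0$, the map $x\mapsto(x+\Pi(x))/2$ is injective and has a $2$-Lipschitz inverse. It sends $\{0<g<\rho\}$ into $\{0<g<\rho/2\}$ and moves these points by at most $\rho/2$. Hence $I(\rho)\le4e^{\gam\rho/2}I(\rho/2)\le5I(\rho/2)$.

Take a smooth $\tilde g$ with $|D\tilde g|\le1$ and $|\tilde g-g|\le\rho/8$. By the coarea formula and Sard's theorem, there is a regular value $r\in(5\rho/8,7\rho/8)$ with $P(\{\tilde g\le r\})\le4I(\rho)/\rho$. Let $E'$ be the union of the components of $\{\tilde g\le r\}$ which meet $E$. The two inclusions hold, and the first gives $I(\rho/2)\le\mu(E'\setminus E)$.
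\end{proof}

We now run the Trotter-Kato approximation on sets. Put $c_0:=a_0/40$, $r_0:=a_0/(4K)$ and $t_r:=r^2/(K(1+r))$.

\begin{lem}\label{lem:scheme}
Let $U_t=\Phi_t(U)$ and $0\le s<t$, and let $E_0\subset U_s$ be nonempty, compact and large. For all sufficiently large $N$, with $h=(t-s)/N$, there are large compact sets $E_1,\dots,E_N$ and smooth sets $E_j'\supset E_j$, $0\le j<N$, such that:
\begin{itemize}
\item[(i)] $\mu(E_j)+c_0hP(E_j')\le\mu(E_j')-c_0hP(E_j')\le\mu(E_{j+1})$;
\item[(ii)] if $\ol B(x,2r)\subset E_0$ and $t-s\le t_r$, then $\ol B(x,r)\subset E_j$ for all $j$;
\item[(iii)] $E_N\subset U_t$, and $E_N+B_{r_0}\subset U_t$ if $t\ge s+1$.
\end{itemize}
\end{lem}

\begin{proof}
Given $E_j$, take $E_j'$ from Lemma \ref{lem:dilate} with $\rho=a_0h$. This gives the first inequality in (i). Move $\pl E_j'$ by $V=\kap$ for time $d_0h$. Then transport the resulting set by the field $3b_0$ during the last third of $[s+jh,s+(j+1)h]$, and call the outcome $E_{j+1}$. By Grayson's theorem \cite{Gr}, an embedded closed curve moving by $V=\kap$ stays smooth and embedded until it shrinks to a point. Disjoint curves stay disjoint.

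By the Brunn-Minkowski inequality, each component of $E'_j$ has area greater than $\gam^{-2}+\rho/\gam=\gam^{-2}+600Kh$. It loses at most $2\pi d_0h$ under the curvature flow, and nothing under transport. So the sets remain large throughout, and the only possible singularities are the disappearance of finitely many holes. At those times $\mu$ is continuous and $P$ does not jump up. During the curvature flow, Lemma \ref{lem:GB} and the first variation formula give
\[
\dot\mu=\int\phi\kap\ge-2\pi\gam P,\qquad \dot P=\int(\kap\,D\phi\cdot n-\phi\kap^2)\le\frac{\gam^2}{4}P.
\]
Up to sign, $b_0\cdot n$ is the tangential derivative of $\psi_0$. Integrating by parts along the boundary, we get during the transport
\[
\dot\mu=3\int\phi\,b_0\cdot n\ge-3\gam KP,\qquad\dot P\le6KP.
\]
For small $h$, we thus have $P\le2P(E_j')$ in both stages, and
\[
\mu(E_j')-\mu(E_{j+1})\le2(2\pi+1)\gam KhP(E_j')\le c_0hP(E_j').
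\]
This proves (i). By comparison with shrinking circles, a disc of radius at least $r$ contained in the set loses at most $(K/r+K)h$ of its radius per step. This proves (ii).

For (iii), take a Lipschitz $w_0\ge0$ with compact support in $U_s$ and $w_0=1$ on $E_0$. The first third of a step replaces $w^h$ by its maximum over discs of radius $\rho$, and the level set flow is consistent with smooth curvature flow \cite{ES}. By induction, $w^h(\cdot,s+jh)\ge1$ on $E_j$. The sets $E_j$ lie in a disc independent of $N$, so Lemma \ref{lem:TK} gives $w(\cdot,t)>0$ on $E_N$ for large $N$. For $|z|\le2r_0$ we have $(1+K)|z|\le a_0$. Hence, by \eqref{lower},
\[
(x,t')\mapsto w\big(x+(1-e^{s-t'})z,t'\big)
\]
is a subsolution to (G). At time $s$ it lies below a multiple of the nonnegative solution defining $U_{t'}$, and so it does at time $t$. This gives (iii), since $1-e^{-1}>1/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:width}]
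\textit{Step 1. Every $U_t$ is large.}
Write $U_t=\{u(\cdot,t)>0\}$ with $0\le u\le1$. Let $Z$ be the set of $(x,t)$ such that $x$ lies in a component of $U_t$ of area at most $\gam^{-2}$. It contains no point with $t=0$. If $(x,s)\notin Z$ and $\ol B(x,2r)\subset U_s$, then this disc lies in a large compact subset of $U_s$. By Lemma \ref{lem:scheme}(ii) and (iii),
\begin{equation}\label{persist}
\big(B(x,r)\times[s,s+t_r]\big)\cap Z=\emptyset.
\end{equation}
Suppose that $Z\ne\emptyset$. For small $\del>0$, the function $u-\del\zeta$ attains a positive maximum over $\ol Z$ at some $(x_0,t_0)$. Since $u>0$ near this point, \eqref{persist} is available there with a fixed $r$. It shows that $t_0>0$, and that all $(x,s)$ close to $(x_0,t_0)$ with $s<t_0$ belong to $Z$. Thus $u-\del\zeta$ has a maximum at $(x_0,t_0)$ over a backward neighborhood. This is impossible, as $\del\zeta$ is a strict supersolution.

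It now follows from Lemma \ref{lem:scheme}(i) and (iii), by letting $E_0$ exhaust $U_s$, that $t\mapsto\mu(U_t)$ is nondecreasing.

\smallskip
\textit{Step 2. If $0\in U_{s_0}$, then $\mu(U_{s_0})\ge\mu_0$ for some $\mu_0=\mu_0(K)>0$.}
If $s_0\le1$, then $\dist(0,A)\le R_0+R_1$ by \eqref{finite}, and it suffices to use $\mu(U_{s_0})\ge\mu(U_0)$. Let $s_0>1$. Put $c_1:=\frac14\inf\{\phi(x):|x|\le R_1+1\}$, and assume that $\mu(U_{s_0})\le c_1$.

Fix $s\in[s_0-1,s_0)$. By \eqref{finite} and Step 1, $U_s$ contains a path $\Gamma$ from some $x\in B_{R_1}$ to $\pl B(x,1)$. If a smooth set $E$ contains $\Gamma$, then every circle about $x$ with radius in $(1/2,1)$ either meets $\pl E$ or lies in $E$. Hence $P(E)+\mu(E)\ge2c_1$.

Choose $r$ with $\Gamma+\ol B_{2r}\subset U_s$, and apply Lemma \ref{lem:scheme} with $s<t\le\min\{s+t_r,s_0\}$ and any admissible $E_0\supset\Gamma+\ol B_{2r}$. All the sets $E_j'$ contain $\Gamma$, so for small $h$,
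\[
2c_1\le P(E_j')+\mu(E_j')\le2P(E_j')+\mu(E_N)\le2P(E_j')+c_1.
\]
Summing Lemma \ref{lem:scheme}(i) over $j$ and letting $E_0$ exhaust $U_s$, we obtain $\mu(U_t)\ge\mu(U_s)+c_0c_1(t-s)/2$. The nondecreasing function $\mu(U_s)$ therefore has derivative at least $c_0c_1/2$ almost everywhere in $[s_0-1,s_0]$, and $\mu(U_{s_0})\ge c_0c_1/2$.

\smallskip
\textit{Step 3. Conclusion.}
The hypotheses are invariant under translations, so it is enough to show that $0\in U_s$ implies $B_{R_0}\subset U_t$. Choose $\del\in(0,\mu_0/2)$ with $2\del<\mu(B(y,r_0))$ for all $y\in B_{R_0}$. By the relative isoperimetric inequality in a disc whose complement has $\mu$-measure less than $\del/2$, there is $c_2\in(0,1)$ such that every smooth set with $P(E)<c_2$ satisfies $\min\{\mu(E),\mu(\R^2\setminus E)\}<\del$.

Fix an integer $T>\mu(\R^2)/(c_0c_2)$, and let $t\ge s+T$. By Step 2, we can apply Lemma \ref{lem:scheme} with $\mu(E_0)\ge\del$. Since $c_0h\sum_jP(E_j')\le\mu(\R^2)$, we have $P(E_j')<c_2$ for some $j$. Then $\mu(\R^2\setminus E_j')<\del$, and for small $h$,
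\[
\mu(\R^2\setminus E_N)\le\mu(\R^2\setminus E_{j+1})\le\del+c_0h<2\del.
\]
Thus $E_N$ meets $B(y,r_0)$ for every $y\in B_{R_0}$, and Lemma \ref{lem:scheme}(iii) gives $B_{R_0}\subset U_t$.
\end{proof}

\subsection{The curvature G-equation}
For $\ep\in(0,1)$, let $u^\ep$ solve
\begin{equation}\label{G-ep}
u^\ep_t=F\Big(\frac x\ep,\frac t\ep,Du^\ep,\ep D^2u^\ep\Big)\quad\text{in }\R^2\times(0,\infty),\qquad u^\ep(\cdot,0)=u_0.
\end{equation}

\begin{thm}\label{thm:G}
Let $(a,d,b)$ be stationary ergodic, and assume \eqref{H1} and \eqref{H2}. There is a deterministic, continuous and positively $1$-homogeneous function $\ol H$, positive away from the origin, such that the following holds almost surely. For every $u_0\in\UC(\R^2)$, $u^\ep$ converges locally uniformly on $\R^2\times[0,\infty)$ to the solution of
\[
v_t=\ol H(Dv),\qquad v(\cdot,0)=u_0.
\]
In particular, if $u$ solves {\rm(G)} and $u_0(x)-p\cdot x\in\BUC(\R^2)$, then $u(x,t)/t\to\ol H(p)$ locally uniformly in $x$ as $t\to\infty$.
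\end{thm}

\begin{proof}
Let $\tau(A,x)$ be the least integer $k\ge0$ with $x\in U_k=\Phi_k(A+B_{R_0})$. It is measurable in $\om$, since solutions depend continuously on the coefficients. Property (A1) is clear, and (A2) follows from \eqref{finite} and Proposition \ref{prop:width}. If $\tau(A,\cdot)\le k$ on $E$, then $E+B_{R_0}\subset U_{k+T}$, which gives (A3). If $n=\tau(A,x)\ge k$, then Lemma \ref{lem:local} gives (A4) with $A'=U_{n-k}\cap B(x,\ell_k)$. Proposition \ref{prop:width} also shows that, for real $t\ge0$,
\begin{equation}\label{sandwich}
\{\tau(A,\cdot)\le t-T\}\subset\Phi_t(A+B_{R_0})\subset\{\tau(A,\cdot)\le t+T+1\}.
\end{equation}

Take $c$ from Theorem \ref{thm:main}, fix $\om$ for which its conclusion holds, and set $\ol H(p):=|p|\,c(-p/|p|)$ and $\ol H(0):=0$. Barriers built from $\zeta$ give $|u^\ep(x,t)-u_0(x)|\le\del+C_\del t$ for every $\del>0$. So the upper and lower half-relaxed limits $\ol u,\ul u$ equal $u_0$ at $t=0$. We claim that, for $0<h<t$,
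\begin{align}
\ul u(x,t)&\ge\min_E\ul u(\cdot,t-h)&&\text{if $E$ is compact and }\limsup_{\ep\to0}\tau^\ep(E,x)<h,\label{dpp1}\\
\ol u(x,t)&\le\max_{\ol{\R^2\setminus E}}\ol u(\cdot,t-h)&&\text{if $\R^2\setminus E$ is bounded and }\liminf_{\ep\to0}\tau^\ep(E,x)>h.\label{dpp2}
\end{align}
Indeed, let $s_\ep=\ep\lfloor(t-h)/\ep\rfloor$. If $\lam$ is below the minimum in \eqref{dpp1}, then $\{u^\ep(\cdot,s_\ep)>\lam\}\supset E+B_{\ep R_0}$ for small $\ep$. By time periodicity, \eqref{sandwich} and (A2), $u^\ep>\lam$ in a fixed neighborhood of $(x,t)$. If $\lam$ is above the maximum in \eqref{dpp2}, then $\{u^\ep(\cdot,s_\ep)>\lam\}\subset E$, and in the same way $u^\ep\le\lam$ near $(x,t)$.

Let a smooth $\varphi$ touch $\ul u$ from below at $(x,t)$ with $t>0$. Write $p=D\varphi(x,t)=-|p|e$ with $|e|=1$. Fix $\eta>0$ and $\Lam=\Lam(\eta)$, and for small $h$ set
\[
H=\{y:e\cdot(y-x)\le-c(e)h/(1+2\eta)\},\qquad E=H\cap\ol B(x,\Lam h).
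\]
By Theorem \ref{thm:main} and Lemma \ref{lem:limit}(ii), \eqref{dpp1} applies. Hence
\[
0\ge\min_E\varphi(\cdot,t-h)-\varphi(x,t)\ge-h\varphi_t(x,t)+\frac{h\ol H(p)}{1+2\eta}+o(h).
\]
Letting $h\to0$ and then $\eta\to0$, we get $\varphi_t\ge\ol H(p)$. If $\varphi$ touches $\ol u$ from above, we use instead
\[
H=\{y:e\cdot(y-x)\le-(1+2\eta)c(e)h\},\qquad E=H\cup\{y:|y-x|\ge2\Lam h\}.
\]
Every scaling limit has $m(E,x)>h$, since otherwise Lemma \ref{lem:limit}(ii) would give $m(H,x)\le(1+\eta)h$. So \eqref{dpp2} applies and yields $\varphi_t\le(1+2\eta)\ol H(p)$. The comparison principle for $v_t=\ol H(Dv)$ now gives $\ol u=\ul u=v$.

For the last assertion, we may assume by comparison that $u_0=p\cdot x$. Then $u(x,t)/t=u^{1/t}(x/t,1)\to\ol H(p)$.
\end{proof}

\begin{rem}
The stream function was used only to obtain \eqref{lower} with some $a_0>0$. When $a\equiv1$ and $d$ is constant, the theorem therefore extends to bounded Lipschitz incompressible flows with small mean drift in the spirit of \cite{BIN}, that is, with $\sup|b_R|<1$ for some $R$, where $b_R(x,t)$ is the average of $b(\cdot,t)$ over $B(x,R)$. Indeed, $b-b_R$ has a stream function bounded by $R\sup|b|$.
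\end{rem}

\subsection{The birth and spread equation with a random source}
Let $f(x,\om)$ be stationary ergodic and $K$-Lipschitz in $x$, with $0\le f\le K$. Then $M_f:=\sup_{\R^2}f$ is almost surely constant. We consider
\begin{equation}\label{C-ep}
u^\ep_t=|Du^\ep|+\ep L(Du^\ep,D^2u^\ep)+f(x/\ep),\qquad u^\ep(\cdot,0)=u_0\in\UC(\R^2).
\end{equation}
For small slopes we need the condition
\begin{equation}\label{nucleus}
\bP\big(f>M_f-\del\ \text{on }\ol B_1\big)>0\qquad\text{for every }\del>0.
\end{equation}
It is the random counterpart of the condition in \cite[Section 5.3]{GMOT} under which the speed equals $M_f$. It holds, for instance, for truncated sums of nonnegative bumps centered at Poisson points, whenever these define a source as above.

\begin{thm}\label{thm:C}
There is a deterministic continuous function $c_f$ on $\R^2$, with $\max\{M_f,|p|\}\le c_f(p)\le M_f+|p|$, such that the following holds almost surely.
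\begin{itemize}
\item[(i)] Let $c_f(p)>M_f$, which is the case if $|p|>M_f$. If $u$ solves {\rm(C)} and $u_0(x)-p\cdot x\in\BUC(\R^2)$, then $u(x,t)/t\to c_f(p)$ locally uniformly in $x$.
\item[(ii)] Under \eqref{nucleus}, this conclusion holds for every $p$. Moreover, the solution to \eqref{C-ep} converges locally uniformly to the solution of $v_t=c_f(Dv)$ with $v(\cdot,0)=u_0$.
\end{itemize}
\end{thm}

\begin{proof}
\textit{Step 1. Definition of $c_f$.}
For $\lam>M_f$, apply Theorem \ref{thm:G} with $a=d=1/(\lam-f)$, $b=0$ and $\sig(s)=s_+$. Denote the operator by $F_\lam$ and the effective Hamiltonian by $\ol H_\lam$. We have $F_\lam\ge0$ and $F_\lam=\frac{\lam'-f}{\lam-f}F_{\lam'}$. By comparison and rescaling of time, for $\lam<\lam'$,
\[
\frac{\lam'}{\lam}\ol H_{\lam'}\le\ol H_\lam\le\frac{\lam'-M_f}{\lam-M_f}\ol H_{\lam'},\qquad\frac{|p|}{\lam}\le\ol H_\lam(p)\le\frac{|p|}{\lam-M_f}.
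\]
So $\ol H_\lam(p)$ is continuous and strictly decreasing in $\lam$ for $p\ne0$. Set
\[
c_f(p):=\inf\{\lam>M_f:\ol H_\lam(p)\le1\}.
\]
For $\lam>M_f$, the numbers $c_f(p)-\lam$ and $\ol H_\lam(p)-1$ have the same sign. Hence $c_f$ is continuous and satisfies the stated bounds. Fix $\om$ such that Theorem \ref{thm:G} holds for all rational $\lam>M_f$.

\smallskip
\textit{Step 2. Correctors.}
Fix such a $\lam$, $p\ne0$ and $x_0\in\R^2$, and put $\nu=\ol H_\lam(p)$. Let $w^\ep$ solve \eqref{G-ep} for $F_\lam$ with initial data $p\cdot(x-x_0)-1$. It is nondecreasing in $t$. Define
\[
t^\ep_+(x):=\inf\{t:w^\ep(x,t)>0\},\qquad t^\ep_-(x):=\min\{t:w^\ep(x,t)\ge0\},\qquad v^\ep_\pm:=-\nu t^\ep_\pm.
\]
By Theorem \ref{thm:G}, $v^\ep_\pm\to p\cdot(x-x_0)-1$ uniformly near $x_0$. Proposition \ref{prop:width} applies to every open superlevel set of $w^\ep$, and gives
\begin{equation}\label{v-lip}
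|v^\ep_\pm(x)-v^\ep_\pm(y)|\le C(\ep+|x-y|).
\end{equation}
If $\varphi$ touches $-t^\ep_+$ from below near $x_0$, then $\varphi(x)+t$ touches the supersolution $\mathbf 1_{\{w^\ep>0\}}$ from below. Hence the lower semicontinuous function $v=v^\ep_+$ satisfies
\[
|Dv|+\ep L(Dv,D^2v)\le\nu(\lam-f(x/\ep))
\]
near $x_0$. Using $\mathbf 1_{\{w^\ep\ge0\}}$ and $\lam-f>0$, we obtain the reverse inequality for the upper semicontinuous function $v^\ep_-$. Thus, near $x_0$, $v^\ep_++\lam t$ is a supersolution to \eqref{C-ep} if $\lam>c_f(p)$, and $v^\ep_-+\lam t$ is a subsolution if $\lam<c_f(p)$. For $p=0$, the first statement holds with $v^\ep_+=0$.

\smallskip
\textit{Step 3. Perturbed test functions.}
We use the method of \cite{E} with a doubling of variables; compare \cite{CM,AC}. Let $\ol u,\ul u$ be the half-relaxed limits for \eqref{C-ep}. As before, they equal $u_0$ at $t=0$. Suppose that $\ol u-\varphi$ has a strict local maximum at $(x_0,t_0)$ with $t_0>0$. Let $p=D\varphi(x_0,t_0)$, and take a rational $\lam>c_f(p)$. For fixed large $N$, maximize
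\[
u^\ep(x,t)-\varphi(x,t)+p\cdot x-v^\ep_+(y)-N\ep^{-3}|x-y|^4
\]
over $x,y$ in a small closed disc about $x_0$ and $t$ near $t_0$. Comparing with $y=x$ and using \eqref{v-lip}, we find that $z=(x-y)/\ep$ satisfies $|z|\le CN^{-1/4}$ at a maximum point. Along a subsequence, the maximum points tend to $(x_0,x_0,t_0)$.

Put $q=4N|z|^2z$, and let $J$ be the Hessian of $(x',y')\mapsto N|x'-y'|^4$ at $x'-y'=z$. By \cite[Theorem 3.2]{CIL}, there are matrices $X,Y$ with
\[
-(1+\|J\|)I\le\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le J+J^2
\]
such that, as $\ep\to0$,
\[
\varphi_t\le|q+o(1)|+L^\ast(q+o(1),X+o(1))+f(x/\ep),\qquad\lam\ge|q|+L_\ast(q,Y)+f(y/\ep).
\]
Pass to limits of $z,q,X,Y$, keeping the notation. If $q\ne0$, we use $X\le Y$. If $q=0$, then $J=0$ and $X\le0\le Y$. In both cases $L^\ast(q,X)\le L_\ast(q,Y)$, and so $\varphi_t(x_0,t_0)\le\lam+CN^{-1/4}$. Letting $N\to\infty$ and $\lam\to c_f(p)$, we conclude that $\ol u$ is a subsolution to $v_t=c_f(Dv)$.

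The symmetric argument with $v^\ep_-$ and $M_f<\lam<c_f(p)$ shows that a test function touching $\ul u$ from below satisfies $\varphi_t\ge c_f(D\varphi)$, provided that $c_f(D\varphi)>M_f$. It always satisfies $\varphi_t\ge0$, since $u^\ep_t\ge\ep L(Du^\ep,D^2u^\ep)$.

\smallskip
\textit{Step 4. Proof of {\rm(i)}.}
We may assume that $u_0=p\cdot x$. Take a continuous $\chi:\R^2\to[0,1]$, supported in $\{c_f>M_f\}$, with $\chi(p)=1$. By Step 3, $\ul u$ is a supersolution to $v_t=(\chi c_f)(Dv)$. The function $p\cdot x+c_f(p)t$ solves both this equation and $v_t=c_f(Dv)$. By comparison, it coincides with $\ol u$ and $\ul u$.

\smallskip
\textit{Step 5. Proof of {\rm(ii)}.}
It remains to show that $\ul u-M_ft$ is nondecreasing in $t$. Fix a rational $\del>0$ and put $r=1+\del/K$. By \eqref{nucleus} and \eqref{dense}, almost surely, for every $x$ there are $x_\ep\to x$ with $f(\cdot/\ep)\ge M_f-2\del$ on $\ol B(x_\ep,\ep r)$. If $\Theta(1-1/r)\ge M_f$, then
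\[
(y,t)\mapsto(M_f-2\del)t-\Theta\,(|y-x_\ep|-\ep r)_+
\]
is a subsolution to \eqref{C-ep}. Indeed, the first two terms on the right of \eqref{C-ep} add up to at least $\Theta(1-1/r)$ outside the disc, and their sum is nonnegative in the viscosity sense on the closed disc. Let $\lam_0<\ul u(x,s)$. For large $\Theta$ and small $\ep$, we have $u^\ep(y,s)\ge\lam_0-\Theta(|y-x_\ep|-\ep r)_+$ for all $y$. Comparison gives $\ul u(x,t)\ge\lam_0+(M_f-2\del)(t-s)$ for $t>s$, which proves the claim. Hence $\ul u$ is a supersolution to $v_t=c_f(Dv)$, and $\ol u=\ul u$.
\end{proof}

\section{Conclusion}
For planar growth models satisfying (A1)--(A4), ergodicity alone yields an asymptotic speed in every direction. For the curvature G-equation these assumptions hold at any flow intensity, because the weighted area gained by spreading dominates what is lost to curvature and to incompressible transport. This gives stochastic homogenization without convexity, coercivity or mixing. By the examples in \cite{CM,MMTXY}, Theorem \ref{thm:G} has no analogue in three dimensions.

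Two questions are left open. We do not know whether (C) has an asymptotic speed for small slopes when \eqref{nucleus} fails. In that case the speed may be less than $M_f$, and the mobility $1/(\lam-f)$ changes sign. We also do not know whether Theorem \ref{thm:G} holds for all stationary ergodic incompressible flows of mean zero, without a uniform bound on the stream function or on the mean drift.

\begin{thebibliography}{99}
\bibitem{AC} S. Armstrong, P. Cardaliaguet, \emph{Stochastic homogenization of quasilinear Hamilton-Jacobi equations and geometric motions}, J. Eur. Math. Soc. 20 (2018).
\bibitem{BGRS} C. Bahadoran, H. Guiol, K. Ravishankar, E. Saada, \emph{Euler hydrodynamics of one-dimensional attractive particle systems}, Ann. Probab. 34 (2006).
\bibitem{BS} G. Barles, P. E. Souganidis, \emph{Convergence of approximation schemes for fully nonlinear second order equations}, Asymptotic Anal. 4 (1991).
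\bibitem{BIN} D. Burago, S. Ivanov, A. Novikov, \emph{Feeble fish in time-dependent waters and homogenization of the G-equation}, Comm. Pure Appl. Math. 73 (2020).
\bibitem{CM} L. A. Caffarelli, R. Monneau, \emph{Counter-example in three dimension and homogenization of geometric motions in two dimension}, Arch. Ration. Mech. Anal. 212 (2014).
\bibitem{CNS} P. Cardaliaguet, J. Nolen, P. E. Souganidis, \emph{Homogenization and enhancement for the G-equation}, Arch. Ration. Mech. Anal. 199 (2011).
\bibitem{CS} P. Cardaliaguet, P. E. Souganidis, \emph{Homogenization and enhancement of the G-equation in random environments}, Comm. Pure Appl. Math. 66 (2013).
\bibitem{CIL} M. G. Crandall, H. Ishii, P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).
\bibitem{E} L. C. Evans, \emph{The perturbed test function method for viscosity solutions of nonlinear PDE}, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989).
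\bibitem{ES} L. C. Evans, J. Spruck, \emph{Motion of level sets by mean curvature. I}, J. Differential Geom. 33 (1991).
\bibitem{F} W. M. Feldman, \emph{Mean curvature flow with positive random forcing in 2-d}, arXiv:1911.00488.
\bibitem{FS} W. M. Feldman, P. E. Souganidis, \emph{Homogenization and non-homogenization of certain non-convex Hamilton-Jacobi equations}, J. Math. Pures Appl. 108 (2017).
\bibitem{FI} J. Fischer, J. Ingmanns, \emph{Quantitative homogenization of forced geometric motions through random fields of obstacles}, arXiv:2603.12179.
\bibitem{GLXY} H. Gao, Z. Long, J. Xin, Y. Yu, \emph{Existence of an effective burning velocity in a cellular flow for the curvature G-equation proved using a game analysis}, arXiv:2209.09228.
\bibitem{G-book} Y. Giga, \emph{Surface Evolution Equations. A Level Set Approach}, Birkh\"auser, 2006.
\bibitem{GGIS} Y. Giga, S. Goto, H. Ishii, M.-H. Sato, \emph{Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains}, Indiana Univ. Math. J. 40 (1991).
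\bibitem{GMOT} Y. Giga, H. Mitake, T. Ohtsuka, H. V. Tran, \emph{Existence of asymptotic speed of solutions to birth and spread type nonlinear partial differential equations}, arXiv:1808.06312.
\bibitem{GMT} Y. Giga, H. Mitake, H. V. Tran, \emph{On asymptotic speed of solutions to level-set mean curvature flow equations with driving and source terms}, SIAM J. Math. Anal. 48 (2016).
\bibitem{Gr} M. A. Grayson, \emph{The heat equation shrinks embedded plane curves to round points}, J. Differential Geom. 26 (1987).
\bibitem{JKO} V. V. Jikov, S. M. Kozlov, O. A. Oleinik, \emph{Homogenization of Differential Operators and Integral Functionals}, Springer, 1994.
\bibitem{Kn} M. Kneser, \emph{\"Uber den Rand von Parallelk\"orpern}, Math. Nachr. 5 (1951).
\bibitem{LZ} J. Lin, A. Zlato\v s, \emph{Stochastic homogenization for reaction-diffusion equations}, Arch. Ration. Mech. Anal. 232 (2019).
\bibitem{LS} P.-L. Lions, P. E. Souganidis, \emph{Homogenization of degenerate second-order PDE in periodic and almost periodic environments and applications}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005).
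\bibitem{MMTXY} H. Mitake, C. Mooney, H. V. Tran, J. Xin, Y. Yu, \emph{Bifurcation of homogenization and nonhomogenization of the curvature G-equation with shear flows}, arXiv:2303.16304.
\bibitem{NN} J. Nolen, A. Novikov, \emph{Homogenization of the G-equation with incompressible random drift in two dimensions}, Commun. Math. Sci. 9 (2011).
\bibitem{St} J. M. Steele, \emph{Kingman's subadditive ergodic theorem}, Ann. Inst. H. Poincar\'e Probab. Statist. 25 (1989).
\bibitem{XYR} J. Xin, Y. Yu, P. Ronney, \emph{Lagrangian, game theoretic and PDE methods for averaging G-equations in turbulent combustion: existence and beyond}, Bull. Amer. Math. Soc. 61 (2024).
\bibitem{Z} B. Ziliotto, \emph{Stochastic homogenization of nonconvex Hamilton-Jacobi equations: a counterexample}, Comm. Pure Appl. Math. 70 (2017).
\end{thebibliography}

\end{document}
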